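\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\h}{\mathsf h}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}

\title{Conformal invariance of crossing probabilities in two-dimensional Ising models with finite-range interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the crossing probabilities of the critical FK--Ising model converge to the conformally invariant formula of Chelkak and Smirnov, for every finite-range ferromagnetic pair interaction on $\Z^2$ with the symmetries of the square. The non-planar couplings may be arbitrarily strong. The proof constructs a holomorphic fermion directly in the scaling limit, from an asymptotically conserved height increment of two independent currents. It rests on crossing estimates, uniform in the boundary conditions, which we also establish.
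\end{abstract}

\section{Introduction}

\subsection{Outline}

Critical two-dimensional spin systems are expected to have scaling limits that are conformally invariant and independent of the details of the interaction. For the nearest-neighbor Ising model, conformal invariance was established by Smirnov \cite{Smi} and Chelkak--Smirnov \cite{CS}. They start from a fermionic observable which obeys exact linear relations on the lattice. This structure is tied to planarity: van Engelenburg--Heeney--Lis \cite{EHL} showed that exact Pfaffian relations essentially force the graph to be planar.

For weak perturbations of the nearest-neighbor model, renormalization has identified the limits of energy correlations \cite{GGM,AGG} and of boundary spin correlations \cite{CGG}. Two recent preprints treat bulk spin correlations and spin interfaces \cite{OAI}. All of these require the perturbation to be sufficiently small.

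Aizenman--Duminil-Copin--Tassion--Warzel \cite{ADTW} opened a non-perturbative route. For finite-range ferromagnets they showed that long random current paths which cross are likely to be connected. They deduced that critical boundary correlations in the half-plane are asymptotically Pfaffian. Their method does not identify the limit.

Here we prove universality and conformal invariance of crossing probabilities, in arbitrary Jordan domains, for the whole class of models of \cite{ADTW}. We do not prove convergence of interfaces or of bulk spin correlations.

\subsection{The model -- definition and notation}

Let $J:\Z^2\setminus\{0\}\to[0,\infty)$ be invariant under the symmetries of the square, with finite support generating $\Z^2$. Let $R_0$ be its range. The \emph{lattice} is $\Z^2$ with the edges $\{x,y\}$ for which $J(x-y)>0$. Spin configurations have weight $\exp(\beta\sum_{\{x,y\}}J(x-y)\sigma_x\sigma_y)$, and $\beta=\beta_c$ throughout. We write $\omega$ for the associated Fortuin--Kasteleyn (FK) configuration.

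Regions of the plane are identified with the subgraphs they induce, and carry free boundary conditions unless stated otherwise. Put
\[
\La_r(z)=z+[-r,r]^2,\qquad \La_r=\La_r(0),\qquad G_D(x,y)=\av{\sigma_x\sigma_y}_D,\qquad m(n)=\av{\sigma_0}^+_{\La_n}.
\]
For a square $B$, the concentric square of twice the size is $2B$. Constants $c,C$, and those implicit in $\ls$ and $\asymp$, depend on $J$ and on the shapes being considered, but never on the scale. Lengths are larger than a constant depending on $J$, and rounding is ignored.

\subsection{Conformal invariance of crossing probabilities}

A \emph{quad} $Q=(\Omega;I_1,I_2)$ is a Jordan domain with two disjoint closed boundary arcs. The two remaining arcs are $\Gamma_1,\Gamma_2$. There is a unique $t=t(Q)\in(0,1)$ such that $Q$ is conformally equivalent to the upper half-plane with the arcs $[-1/t,-t]$ and $[t,1/t]$.

Rescale the lattice by $1/N$, and keep the sites that lie in $\Omega$ or within distance $R_0/N$ of $I_1\cup I_2$. Let $Z_N^{+\pm}(Q)$ be the partition function with the spins within distance $R_0/N$ of $I_1$ fixed to $+$, and those within that distance of $I_2$ fixed to $\pm$.

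\begin{theorem}\label{main}
For every interaction $J$ as above and every quad $Q$,
\[
\lim_{N\to\infty}\frac{Z_N^{+-}(Q)}{Z_N^{++}(Q)}=t(Q).
\]
Equivalently, when $I_1$ and $I_2$ are wired together, the probability that an open FK path joins them tends to $1-t(Q)$.
\end{theorem}

This is the formula of \cite[Theorem C]{CS}, which uses another wiring convention and reads $(1-t)/(1-t+\sqrt2\,t)$ in our notation. For a square, $t=\sqrt2-1$. The proof does not use the solution of the nearest-neighbor model.

The a priori estimates are of independent interest. A \emph{ring} is the region between two disjoint nested simple polygons with sides parallel to the axes. A \emph{circuit} is a cycle in the ring with odd winding number around its hole.

\begin{theorem}\label{rsw}
For every ring $A$ there is $c>0$ such that the following hold for large $N$.
\begin{enumerate}
\item[(a)] Under any boundary conditions, $\omega$ contains a circuit of $NA$ with probability at least $c$.
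\item[(b)] Under any boundary conditions, with probability at least $c$ no open path joins the two boundaries of $NA$.
\item[(c)] On any graph containing $NA$, the sourceless high-temperature configuration contains a circuit of $NA$ with probability at least $c$.
\item[(d)] For even sets $S$ and $S'$ of sites on the inner and outer boundaries respectively,
$c\av{\sigma_S\sigma_{S'}}_{NA}\le\av{\sigma_S}_{NA}\av{\sigma_{S'}}_{NA}$.
\end{enumerate}
Moreover, $m(n)\asymp m(2n)$, and for each $n$ there is a site $u$ with
\begin{equation}\label{pair}
|u|\asymp n,\qquad G_{\La_n}(0,u)\gs m(n)^2.
\end{equation}
\end{theorem}

In the nearest-neighbor case, (a) and (b) go back to \cite{DHN}. For finite-range models, (b) implies that the transition is continuous and (c) gives crossing estimates for the single current. Both were asked for in \cite[Section 7]{ADTW}.

\subsection{Proof idea of Theorem \ref{main}}

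On a planar graph, two independent currents define a height function \cite{DL,DLQ}. Its increments are products of two order-disorder variables \cite{KC}, one in each copy. We reverse this relation and extract the fermion from the height.

First, we define a height increment using only the long clusters of the pair. These clusters do not cross each other, so the increment is conserved in the scaling limit.

Second, we show that a modification of size $r$ at a flat boundary has influence at most $r^{2-\ep}$ at distance one. The reason is that $1/r$ such modifications do no more than shift the boundary by $r$. It follows that all observables near a boundary point are proportional, up to an error $o(r)$.

Third, we let the first copy live in a thin strip and push a closed contour against its two sides. There the increment factorizes into a kernel of the strip times a field of the second copy. As the width tends to zero, conservation becomes the Cauchy--Riemann equations for this field.

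Finally, in a quad, the ratio of two such holomorphic functions is a M\"obius function of the uniformizing coordinate. Griffiths' inequality determines its values at the four marked points.

\paragraph{Organization of the paper.}
Section \ref{s:rep} recalls the graphical representations. Sections \ref{s:cons}--\ref{s:main} carry out the four steps, assuming Theorem \ref{rsw}. That theorem is proved in Section \ref{s:rsw}. Two gluing arguments are placed in the Appendix.

\section{Graphical representations}\label{s:rep}

\subsection{The high-temperature expansion and the switching principle}\label{s:ht}

Give lattice edges the weights $x_e=\tanh(\beta_cJ_e)$. For a finite graph $G$, let
\[
Z_G(S)=\sum_{\partial\eta=S}\ \prod_{e\in\eta}x_e,\qquad Z_G=Z_G(\emptyset),\qquad \av{\sigma_S}_G=Z_G(S)/Z_G .
\]
Here $\partial\eta$ is the set of \emph{sources}, the vertices of odd degree in the edge set $\eta$. Let $\mathrm P^S_G$ be the corresponding law. Fixed spins are merged into a ghost vertex, at which no parity is imposed. To \emph{wire} a set is to identify its sites. Symmetric difference is written $+$.

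Adding each edge to $\eta\sim\mathrm P_G^S$ with probability $x_e$ gives the FK configuration $\omega$, conditioned on the increasing event that $S$ can be paired in $\omega$. Given $\omega$, the set $\eta$ is uniform among the subgraphs with sources $S$ \cite[Theorem 3.2 and its proof]{ADTW}. Thus reversing the sign of $x_e$ on a set $T$ multiplies $Z_G$ by the probability that every cycle of $\omega$ meets $T$ evenly.

For independent $\eta_1,\eta_2$, let $\xi$ be an independent percolation with parameters $x_e^2$ on the edges common to their two graphs. On these edges put
\[
M=\eta_1\cup\eta_2\cup\xi,\qquad \zeta=\eta_1+\eta_2 .
\]
Then $M$ is the trace of the double random current. An edge of $M\setminus\zeta$ has weight $x_e^2$ whether it lies in both $\eta_i$ or in neither. This gives the \emph{switching principle} \cite{GHS,Aiz}: adding the same subgraph of $M$ to $\eta_1$ and $\eta_2$ preserves $M$, $\zeta$ and the weight.

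Crossings are counted after drawing the edges in general position, close to the straight segments. By the symmetry of $J$, nearby sites of a large rectangle are joined inside it by a path of bounded length. So $\xi$ \emph{attaches} two given paths that cross with probability at least $c$.

We use the following classical results.
\begin{itemize}
\item The FKG and Griffiths inequalities. These include the comparison: with signed couplings and fields, $|\av{\sigma_S}|$ is at most its value in a ferromagnet with larger absolute values.
\item The magnetization is concave, hence subadditive, in nonnegative fields \cite{GHS}.
\item At zero field, $\av{\sigma_{x_1}\cdots\sigma_{x_{2k}}}$ is at most the sum over pairings of products of two-point functions \cite{New}.
\item The two-point function does not decay exponentially at $\beta_c$ \cite{Sim}.
\end{itemize}

\subsection{Two mixing properties}

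Call a region \emph{regular} if the graph coincides there with the lattice and has no sources. Expanding across a regular ring, Theorem \ref{rsw}(d) and Griffiths' inequality give:

\medskip\noindent
\textbf{(M1)} Suppose that the ring separates the graph, with an even number of sources on each side. Changing the graph or the sources on one side changes the law of $\eta$, and the correlations, on the other side by bounded factors.

\medskip
In particular, if $\La_{4r}$ is regular, $\eta$ has a circuit in $\La_{2r}\setminus\La_r$ with probability at least $c$, given its restriction to the outside of $\La_{4r}$.

\medskip\noindent
\textbf{(M2)} Let $R\ge2r$. Suppose that $\La_R\setminus\La_r$ carries a subgraph of the lattice, with arbitrary fields or fixed spins. For a function $f\ge0$ of the spins in $\La_r$, the expectation of $f$ given the spins outside $\La_R$ varies by a factor at most $1+C(r/R)^c$.

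\medskip
To see this, use the inequality of Ding--Song--Sun \cite[Theorem 1.1]{DSS}. In a ferromagnet, for any field $g$ and any field $h\ge0$,
\[
\av{\sigma_o}_{g+h}-\av{\sigma_o}_{g-h}\le\av{\sigma_o}_h-\av{\sigma_o}_{-h}.
\]
Take for $o$ the wired square $\La_r$, take $h=\infty$ outside $\La_R$, and optimize over $g(o)$. This bounds the cross-ratio $Z^{++}Z^{--}/Z^{+-}Z^{-+}$ of the annulus by its value at zero field, which is $1+O((r/R)^c)$ by Theorem \ref{rsw}(b). By FKG, this cross-ratio controls those of all other boundary conditions. Removing edges, fixing spins and changing signs all multiply the weight by a nonnegative function, so (M2) applies to these operations.

\section{An emergent conservation law}\label{s:cons}

In this section lengths are measured in units of $N$, and \emph{whp} means with probability tending to one as $N\to\infty$. Both configurations are regular near the sets under discussion. Except in Lemma \ref{reps}, we may assume by (M1) that they are sourceless on a slightly larger square.

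\subsection{Counting clusters}

The first lemma merges paths scale by scale, in the spirit of \cite{BT}. As in \cite{ADTW}, paths of one configuration are joined by circuits of the other.

\begin{lemma}\label{reps}
Let $U$ be a bounded set whose $s$-neighborhood is regular. Let $\cP$ be a family of paths of $\eta_i$, determined by $\eta_i$, each having a piece of diameter $s$ in $U$. There are subfamilies $\cP_k$ of at most $Ck^2$ \emph{representatives}, determined by $\eta_i$, with the following property. With probability at least $1-Ce^{-ck}$, every member of $\cP$ is connected to a member of $\cP_k$, using members of $\cP$ and edges of $M$ within distance $s$ of $U$.
\end{lemma}

\begin{proof}
For each site visited by the pieces, keep one path whose piece visits it. This defines $\cP_N$. Obtain $\cP_k$ from $\cP_{2k}$ in the same way, with grid squares of side $1/k$ in place of sites. A member of $\cP_{2k}$ visits at least $ck$ well-separated squares, each also visited by a member of $\cP_k$. Around each square, with conditional probability at least $c$, the other configuration has a circuit which $\xi$ attaches to both paths. The step therefore fails with probability at most $Ck^2e^{-ck}$. Sum over the steps.
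\end{proof}

\begin{lemma}\label{count}
(i) The probability that $M$ joins $\La_r$ to $\partial\La_R$ is $O((r/R)^c)$.

(ii) For squares $D^-\Subset D$ and $s>0$, the number of clusters of $M\cap D$ containing a path of diameter $s$ in $D^-$ has bounded moments of all orders.
\end{lemma}

\begin{proof}
(i) We use a wiring argument as in \cite{DLQ}. It applies to sourceless configurations on any graphs $G_1,G_2$ which agree in $\La_R$ with the same subgraph of the lattice. Suppose that $C$ does not reach $\partial\La_R$. The probability that it is the cluster of $\La_r$ is a local weight times $\prod_iZ_{G_i\setminus C}/Z_{G_i}$. By Griffiths' inequality, this decreases when the outside of $\La_R$ is wired. Wire $\La_r$ by the same argument. By switching, the connection probability is now the squared correlation of the two wired sets. Apply Theorem \ref{rsw}(b).

(ii) By a finite covering, it suffices to count the clusters of $M\cap\La_{3r}$ that cross $\La_{2r}\setminus\La_r$. Declare two sites of $\La_{2r}$ equivalent if they lie in one component of $\eta_1$ or of $\eta_2$, or are joined by an edge of $\xi$, and take the transitive closure. Explore the classes one at a time, revealing entire components of $\eta_1$ and $\eta_2$. What remains is always sourceless. By the argument for (i), the number of classes containing a crossing has a geometric tail. If a class meets several clusters of $M\cap\La_{3r}$, each of them contains a path of $\eta_1$ or $\eta_2$ from $\La_{2r}$ to $\partial\La_{3r}$. Lemma \ref{reps} bounds the number of such clusters.
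\end{proof}

For a square $B$, consider the clusters of $M\cap B$ joining $\frac12B$ to $\partial B$. Their first sites, in a fixed order, are the \emph{anchors} of $B$. They depend only on $M\cap B$, and their number has bounded moments.

\subsection{Long clusters do not cross}

Fix squares $D^-\Subset D^0\Subset D$.

\begin{lemma}\label{private}
Let $q\subset D^0$ be a path of $\eta_i$ of diameter at least $s$, and let $y$ be a point within distance $\rho$ of $q$, both determined by $\eta_i$. With probability tending to one as $N\to\infty$ and then $\rho\to0$, the cluster of $q$ is the only cluster of $M\cap D$ of diameter at least $s$ that meets $\La_\rho(y)$.
\end{lemma}

\begin{proof}
Write $\xi$ as a union of two independent percolations $\xi',\xi''$. Take about $\log(1/\rho)$ separated rings around $y$, with radii between $\rho$ and $\sqrt\rho$. With probability tending to one, a positive fraction of them contain a circuit of the other configuration which $\xi'$ attaches to $q$.

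A cluster of diameter $s$ meeting $\La_\rho(y)$ contains an anchor of one of boundedly many small squares at a fixed distance from $y$. These anchors do not depend on $\xi''$ in the rings. Fix one of them. Reveal everything except $\xi''$ near the circuits, and then reveal the rest one circuit at a time, from the outside in. To reach $\La_\rho(y)$, the cluster of the anchor must come within bounded distance of each circuit before the edges near that circuit are revealed. Each time, it is attached with probability at least $c$.
\end{proof}

A \emph{strand} is a cycle of $\eta_1$ or $\eta_2$ in $D^0$, or a path of $\eta_1$ or $\eta_2$ in $D^0$ with both ends on $\partial D^0$. It \emph{separates} two points if it crosses the segment between them an odd number of times.

\begin{lemma}\label{nocross}
Fix $\rho>0$. Whp the following holds. If a strand $q$ separates two sites which are connected in $M\cap D^-$ and lie at distance at least $\rho$ from $q$, then $q$ belongs to their cluster in $M\cap D$.
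\end{lemma}

\begin{proof}
We may assume that $\rho$ is small. By a union bound, fix $i$ with $q\subset\eta_i$, and fix squares $B,B'$ of radius $\rho/100$ with the two sites in $\frac12B,\frac12B'$. Their cluster $\cK$ contains anchors $a\in B$ and $a'\in B'$ joined in $D^-\cup B\cup B'$. Let $\gamma$ be the first such path of $M$. Suppose that $q\not\subset\cK$.

Apply Lemmas \ref{reps} and \ref{private} to the strands of $\eta_i$ that avoid $2B\cup2B'$ and separate $B$ from $B'$. We may then assume that the ends of $q$ are at distance at least $\rho'$ from $\cK$, outside an event whose probability tends to zero with $\rho'$.

Since $\gamma$ crosses $q$ an odd number of times, so does one of $\eta_i\cap\cK$ and $(\eta_i\cap\cK)+\gamma$. Cycles in $D^0$ cross $q$ evenly. Hence this set contains a path $q'$ in $D^0$, with ends in $\partial D^0\cup\{a,a'\}$, that crosses $q$ an odd number of times.

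Define the \emph{types} of $q$ and $q'$ as follows. Record, for each end, the boundary arc of length $\rho'/10$ or the square $B,B'$ that contains it. Record also the side of $q$ on which $B$ lies. There are boundedly many types, and any two paths of the types of $q$ and $q'$ cross.

We claim that whp any two paths of $\eta_i$ of two such types are connected in $M\cap D$. By Lemma \ref{reps}, it suffices to connect boundedly many pairs of representatives. Each pair crosses at a point outside $2B\cup2B'$, determined by $\eta_i$. There are $c\log N$ rings around this point, and whp one of them contains a circuit of the other configuration attached to both paths. This proves the claim and excludes the first alternative.

For the second alternative, switch along $\gamma$. The resulting measure is dominated by the sum, over pairs of anchors, of the weights with sources $\{a,a'\}$ in both configurations. By switching and Lemma \ref{count}, this sum has bounded mass. Given the configuration in $B\cup B'$, it describes two independent configurations with sources in $B\cup B'$. So the claim applies to it as well. As $M$ is unchanged, the second alternative is excluded.
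\end{proof}

\subsection{The height increment}

Let $\chi$ be a $\pm1$-valued function on the plane which changes sign across the edges of $\zeta$. It is defined up to a global sign on any simply connected regular region. For a cluster $C$, let $f_C(z,z')=\pm1$ be the parity of the number of crossings of $\zeta\cap C$ with the segment $[z,z']$.

Let $e=[z,z']$ be a segment in $\La_{r/2}(o)$. Take $D=\La_\tau(o)$, with $\tau$ uniform in $[3r,4r]$. A cluster $C$ of $M\cap D$ is \emph{separating} if it meets $\partial D$ and $f_C(z,z')=-1$. For such a cluster set
\begin{equation}\label{lambda}
\lambda_e(C)=\chi(z)\prod_{C'\ne C}f_{C'}\big(z,y(C,C')\big),
\end{equation}
where $y(C,C')$ is a site of $C\cap\La_r(o)$ farthest from $C'$. Set $\lambda_e(C)=0$ for all other clusters. This depends only on $(M,\zeta)$.

Since $\chi(z)=\chi(o)\prod_Cf_C(o,z)$, we can write
\begin{equation}\label{exact}
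\lambda_e(C)=\tfrac12s(C)\big(f_C(o,z)-f_C(o,z')\big)
\end{equation}
for $C$ meeting $\partial D$, with a sign $s(C)$ that does not depend on $e$. So $\lambda$ is exactly additive as long as $D$ is fixed. The next statement says that the choice of $D$ is asymptotically irrelevant.

\begin{proposition}\label{cons}
Let $e_1,\dots,e_n$ form a closed polygon, each segment having its own square. Let $D'$ be a square chosen as above, with parameters $r',o'$ such that $\La_{r'/2}(o')$ contains all the others. Whp, every cluster $\cK$ of $M\cap D'$ that meets $\partial D'$ satisfies
\[
\sum_j\sum_{C\subset\cK}\lambda_{e_j}(C)=0 .
\]
\end{proposition}

\begin{proof}
By \eqref{exact}, it suffices to show for one segment $e=[z,z']$ that $\sum_{C\subset\cK}\lambda_e(C)=\lambda'_e(\cK)$, where $\lambda'$ is computed in $D'$. Call a cluster \emph{long} if its diameter is at least $r/100$. Up to an event of arbitrarily small probability, we may make two assumptions.

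First, sites of $\La_r(o)$ in the same long cluster are already connected in a slightly smaller square $D^-$. Indeed, the number of mergers as $\tau$ grows is tight by Lemma \ref{count}. The same holds for $D'$. So Lemma \ref{nocross} applies to any two such sites.

Second, by Lemma \ref{count}(i), long clusters stay away from $z$ and $z'$. Each separating $C$ contains a strand $q_C$ that separates $z$ from $z'$, and by Lemma \ref{reps} we may take it among boundedly many representatives. Let $y_C\le y_C^+$ be the first and last points of $e$ within distance $\rho/10$ of $q_C$. By Lemma \ref{private}, for small $\rho$ no other long cluster comes within distance $\rho$ of these two points.

By Lemma \ref{nocross}, we may replace $y(C,C')$ by $y_C$ in \eqref{lambda} when $C'$ is long. A short cluster contributes the parity of its winding around $z$. Both statements also hold in $D'$. Therefore
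\begin{equation}\label{inside}
\lambda_e(C)=s\prod_{C'\subset\cK,\ C'\ne C}f_{C'}(z,y_C)\qquad\text{for separating }C\subset\cK,
\end{equation}
where the sign $s$ depends only on $\cK$, and equals $\lambda'_e(\cK)$ if $\cK$ is separating.

Let $C'\ne C$ be long. By Lemma \ref{nocross}, $f_{C'}(y_C,y_C^+)=1$. By the same lemma, $C'$ cannot meet both $[z,y_C]$ and $[y_C^+,z']$, which $q_C$ separates. So a non-separating $C'$ contributes $1$ to \eqref{inside}.

Now let $C'$ be separating. If $y_{C'}<y_C$, then $C'$ has a site on the $z$ side of $q_C$, at distance at least $\rho/2$ from $q_C$. Hence it misses $[y_C^+,z']$ and contributes $-1$. Similarly, if $y^+_{C'}>y^+_C$, it contributes $1$. Thus neither of the intervals $[y_C,y_C^+]$ and $[y_{C'},y_{C'}^+]$ contains the other, and $C'$ contributes $-1$ exactly when $y_{C'}<y_C$.

The terms \eqref{inside} therefore alternate. Their sum is $s$ if their number is odd, that is, if $\cK$ is separating. It is zero otherwise.
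\end{proof}

\section{Observables near a flat boundary}\label{s:flat}

\subsection{Operators and states}

An \emph{operator} in a square $B$ is an expression $O=\sum_So_S\sigma_S$, to be inserted after the edges of $B$ have been removed. Any weighted sum over configurations of $\eta$ in $B$, possibly with extra sources, defines one. It is \emph{odd} if only odd sets $S$ occur. Put
\[
\|O\|=\sum_S|o_S|\,Z^+_{2B\setminus B}(S)\big/Z^+_{2B},
\]
where the superscript fixes the spins outside $2B$ to $+$. Let $\mu_B$ be the positive operator of norm one for which only $S=\emptyset$ occurs. The same definitions apply to half-squares at a flat boundary, whose boundary condition is then kept in $Z^+$.

A \emph{tail} is a curve from $B$ to a reference point, along which the signs of the $x_e$ are reversed. Moving it across sites flips their spins. In particular, a tail pressed against a $+$ boundary turns the fixed spins along it into $-$. Turning it once around $B$ changes the sign of every odd operator.

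A \emph{pure state} $X$ consists of an Ising system, a tail which is dragged along as $B$ moves, and a constant $\mathcal N>0$. We set
\[
O(X)=\mathcal N^{-1}\sum_So_SZ_{X\setminus B}(S).
\]
A \emph{state} is a linear combination of pure states. Its regular region excludes the reference points. Let $|X|_B$ be the supremum of $|O(X)|$ over odd operators of norm one in $B$. Griffiths' comparison gives
\begin{equation}\label{dom}
|O(X)|\le\|O\|\,\mu_B(X)\qquad\text{for pure }X .
\end{equation}
By (M2), an operator in $B$ is also an operator of norm $O(\|O\|)$ in any square containing $2B$. For an odd operator in a regular region, Theorem \ref{rsw}(b) gains the probability of an open path between the two squares:
\begin{equation}\label{gain}
|X|_{\La_r(z)}\ls(r/R)^c\,|X|_{\La_R(z)} .
\end{equation}

We now turn $\lambda_e$ into an operator $\h(e)$ acting on two systems. Sum over the configurations $(\eta_1,\eta_2,M)$ in $D$ and over the clusters $C$, with the extra weight $\lambda_e(C)$. In each term, give both $\eta_1$ and $\eta_2$ an extra source at the first site of $C$. Then average over $\tau$. The factor $\chi(z)$ is produced by giving each system a tail from $z$, the two tails coinciding in $D$.

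Thus $\h(e)=\sum O\otimes O'$ with odd operators $O,O'$. Switching the two extra sources to the ghost bounds $\sum\|O\|\|O'\|$ by the expected number of separating clusters. This is bounded by Lemma \ref{count}.

Switching also moves the extra sources freely within a cluster of $D'$. So the sum of $\h(e_j)$ around a closed polygon has norm at most $\mathbb E\sum_\cK|\sum_j\sum_{C\subset\cK}\lambda_{e_j}(C)|$. This tends to zero by Proposition \ref{cons} and Lemma \ref{count}. Larger polygons can be cut into small ones. We conclude:

\medskip\noindent
\textbf{(C)} Let $Y,X$ be states with $|Y|_B,|X|_B$ locally bounded. Up to $o(1)$, the sum $\h(\gamma;Y,X)$ along a polygonal path $\gamma$ depends only on its homotopy class in the region where both are regular.

\subsection{The boundary influence has exponent two}

Consider the upper half-plane with either a free or a $+$ boundary, and let $B_r$ be its part in $\La_r$. Let $f\ge0$ be a function of the spins in $B_r$, assumed even in the free case. Let $e^{\Delta(r,R)}$ be the largest factor by which the expectation of such an $f$, given the spins outside $B_R$, can vary. By (M2), $\Delta(r,R)\ls(r/R)^c$. Conditioning at an intermediate radius gives
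\begin{equation}\label{sub}
\Delta(r,R)\ls\Delta(r,\rho)\,\Delta(2\rho,R),\qquad 2r\le\rho\le R/4 .
\end{equation}

\begin{proposition}\label{two}
In both cases, $\Delta(r,R)\le C_\ep(r/R)^{2-\ep}$ for all $\ep>0$ and $R\ge2r$.
\end{proposition}

\begin{proof}
Let $a>0$ be the supremum of the exponents for which such a bound holds, and suppose that $a<2$. Fix a small $\ep$ and put $a'=a-\ep$. There are $r,R$, with $\theta=r/R$ arbitrarily small, such that $\Delta:=\Delta(r,R)\ge\theta^{a+\ep}$. Passing to the subinterval of $[r,R]$ that maximizes $\Delta/\theta^{a+\ep}$, we also have $\Delta(100r,R/100)\ls\Delta$.

To \emph{fill} a set means to delete it in the free case, and to fix it to $+$ in the other case. We compare two conditions $\circ,\bullet$ outside a half-square. They are (free, wired) in the free case and $(+,-)$ in the other. By FKG, filling increases $\Phi=\log(Z^\circ/Z^\bullet)$.

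\medskip\noindent
\emph{Step 1: one bump.} Impose the two conditions outside $B_{R/5}$, and let $d$ be the increase of $\Phi$ when $B_{10r}$ is filled. We claim that $d\gs\Delta$.

In the $+$ case, FKG shows that under any outer condition the law of the spins in $B_{10r}$ is pointwise at least $e^{-d}$ times their law under $\circ$. With (M2), this gives the claim.

In the free case, let $T(\varsigma,\varsigma')$ be the partition function with spins $\varsigma'$ outside $B_R$ and $\pm\varsigma$ on $B_r$, summed over the sign. We must bound its cross-ratios. Fix a small $h$ and delete the sites of $B_r$ below height $hr$. Up to a factor depending only on $\varsigma$, this alters the system only in two corners of size $hr$. By (M2), it multiplies $T$ by the expectation of an even function of the spins in $B_{2r}$ with relative oscillation $O(h^c)$. So the logarithms of the cross-ratios change by $O(h^c\Delta)$.

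Expand the modified $T$ across $\mathcal A=B_{R/5}\setminus B_{10r}$. Up to factors depending on only one of $\varsigma,\varsigma'$, it equals
\[
\sum_{S,S'\text{ even}}a_Sb_{S'}\big(\av{\sigma_S}_{\mathcal A}\av{\sigma_{S'}}_{\mathcal A}+K(S,S')\big),\qquad K\ge0,
\]
where $a_S$ and $b_{S'}$ are the correlations of the inner and outer parts. Griffiths' comparison gives $|b_{S'}|\le b^+_{S'}$, the value for $\varsigma'=+$. It also bounds $|a_S|$ by the value with $[-r,r]\times[hr,r]$ wired. By (M1), the latter is at most $C_ha^0_S$, where $a^0_S$ is the value in the intact $B_{10r}$.

The first term of the sum factorizes. By (M2), it is comparable to its value for $(a^0,b^+)$. For $(a^0,b^+)$, the second term divided by the first is at most $e^d-1$. Hence $\Delta\le C_hd+Ch^c\Delta$, which proves the claim.

\medskip\noindent
\emph{Step 2: a good layer.} Now impose the two conditions outside $B_{R/10}$, and replace $\bullet$ by $\circ$ below height $2hR$. Bringing the conditions closer can only increase $d$. By (M2), the replacement changes $d$ by $O(h^c\Delta)$. So for small fixed $h$, the following holds for all $|x|,y\le hR$: once everything below height $y$ is filled, filling the \emph{bump} of radius $10r$ at $(x,y)$ increases $\Phi$ by at least $c\Delta$.

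By (M2), filling everything below height $hR$ increases $\Phi$ by at most $C_h$. We may thus fix $y$ so that filling the next layer, of thickness $10r$, increases $\Phi$ by $O(\theta)$.

\medskip\noindent
\emph{Step 3: many bumps.} Place $n=\theta^{-(a'-4\ep)/\max(a',1)}$ bumps in this layer, with spacing $\ell=hR/n$. Then
\[
\Sigma:=\sum_{k\le n}(r/k\ell)^{a'}\ls\theta^{3\ep}.
\]
We claim that $\Delta(\rho,\rho')\ls(\rho/\rho')^{a'}$ still holds, for half-squares centered at a bump and $\rho'\le R/100$, when any set of the other bumps is filled.

Argue by induction on $\rho'$, using \eqref{sub} in blocks of a large fixed ratio $K$. Without bumps, the definition of $a$ makes the influence across a block much smaller than $K^{-a'}$. Choose the two radii of the block at distance $\gs\ell/K$ from the other bumps. By induction, a bump at distance $\rho$ from these radii multiplies all partition functions of the block by one number, up to a factor $1+O_K((r/\rho)^{a'})$. So the bumps change the influence by $O_K(\Sigma)$, which is negligible. This proves the claim.

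Consider two bumps at distance $\rho$. Given the spins at distance $\rho/3$ from them, the functions that fill them have conditional expectations of relative oscillation $O((r/\rho)^{a'})$. Their relative covariance therefore differs under $\circ$ and $\bullet$ by $O((r/\rho)^{2a'}(\rho/R)^{a'})$. This bounds the effect of filling one bump on the increment of $\Phi$ due to the other. The sum over all other bumps is $O(\theta^{a'}\Sigma)=o(\Delta)$.

Filling all the bumps thus increases $\Phi$ by at least $cn\Delta$. By Step 2, $n\theta^{a+\ep}\ls\theta$. Letting $\theta\to0$ and then $\ep\to0$ gives $a-\min(a,1)\ge1$, a contradiction.
\end{proof}

\subsection{All boundary observables are proportional}

A pure state is \emph{standard} at the origin, at scale $R$, if it coincides in $B_{2R}$ with one of two systems:
\begin{itemize}
\item the free half-plane, with the tail absorbed in the operator;
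\item the half-plane with boundary spins $-$ to the left of the origin and $+$ to the right.
\end{itemize}
The opposite pattern of signs reduces to the second case by a global flip, which changes the sign of odd operators.

Let $p(r,R)$ be the probability that no open path in $B_R\setminus B_r$ joins the two flat sides, when these are wired together and the two ends are free. By Theorem \ref{rsw}, $p(r,2r)\ge c$ and $p(r,R)\ls(r/R)^c$. By (M2), in the second case,
\begin{equation}\label{quasi}
\mu_{B_r}(X)\asymp p(r,R)\,\mu_{B_R}(X),\qquad p(r,R)\asymp p(r,\rho)\,p(\rho,R).
\end{equation}

\begin{lemma}\label{rank}
For $R\ge Cr$ there are an operator $P$ and a state $X_0$ such that
\begin{equation}\label{det}
|O(X)P(X_0)-O(X_0)P(X)|\ls(r/R)^{2-\ep}\,\|O\|\,\mu_{B_R}(X)
\end{equation}
for every standard $X$ and every operator $O$ in $B_r$, assumed odd in the free case.
\begin{itemize}
\item For fixed boundary spins, $P=\mu_{B_r}$ and $P(X_0)\asymp p(r,R)$.
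\item In the free case, $P=\mu_{B_r}\sigma_v/m(r)$ for a site $v$ at height $\asymp r$, and $P(X_0)\gs r/R$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $X_0$ be the standard system on $B_R$ with free outer sides, normalized by the ferromagnetic partition function. In the free case, also insert $\sigma_y/m(R)$ at a site $y$ of height $\asymp R$.

Expand the part of $X$ outside $B_R$ in monomials $\sigma_{S'}$. By Griffiths' comparison, the coefficients are dominated by those of the $+$ condition outside $B_{2R}$, times $\mu_{B_R}(X)$. The two products in \eqref{det} are then sums over pairs of configurations on $B_R\setminus B_r$, with signs that depend only on $\zeta$.

Take a monomial $\sigma_S$ of $O$. By switching, the terms cancel when $S$ (or $S+\{v\}$ in the free case) can be paired in $M$, possibly with the ghost. By switching again, the remaining terms have total absolute weight
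\[
\av{\sigma_S\sigma_{S'}}-\av{\sigma_S}\av{\sigma_{S'}},\qquad\text{respectively}\qquad
\av{\sigma_S\sigma_v\sigma_y\sigma_{S'}}-\av{\sigma_S\sigma_v}\av{\sigma_y\sigma_{S'}},
\]
computed in the ferromagnetic system. Now sum over $S$ and $S'$. The result measures how the expectation of an inner observable depends on the outer condition. Given the spins outside $B_{Cr}$, this observable has expectation $O(\|O\|)$. In the free case it is even and has expectation $O(\|O\|m(r))$, while $\sigma_y$ contributes $O(m(R))$. Proposition \ref{two} now gives \eqref{det}.

It remains to choose $v$ and $y$. By \eqref{pair}, some square of radius $cR$ contains sites $y,y'$ with correlation $\gs m(R)^2$, at distance $\asymp R$ above and below the axis. Cover its row at height $10r$ by $O(R/r)$ squares $b$ of side $cr$. Fixing them to $+$ separates $y$ from $y'$, and so gives $y$ a magnetization $\gs m(R)$. By subadditivity, wiring just one of them gives $\av{\sigma_y\sigma_b}\gs m(R)\,r/R$, in the part of the square above height $r$. Translate so that $b$ lies above the origin. By \eqref{pair}, some $v$ at distance $\asymp r$ from $b$ has $\av{\sigma_b\sigma_v}\gs m(r)$. Apply Griffiths' inequality, and remove the wiring by (M1).
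\end{proof}

\section{The holomorphic fermion}\label{s:fermion}

Lengths are again in units of $N$, and we pass to the limit $N\to\infty$ along an ultrafilter. A state is now a sequence of states with $|X|_B$ locally bounded. All estimates are uniform in the lattice position, so they may be averaged over translations.

Put $p(r)=p(r,1)$ for small $r$, $p(r)=1/p(1,r)$ for large $r$, and $p(r)=1$ in between. Then $p(r,R)\asymp p(r)/p(R)$.

\subsection{The height increment does not vanish}

Fix $L>0$ and a small constant $s$. Let $S$ be a square of side $L$, inside a much larger box with $+$ boundary. Wire, separately, two squares $b,b'\subset S$ of side $sL$, at distance $3sL$ from opposite sides of $S$. Call the resulting graph $G$. Let $H$ be $G$ with all spins outside $S$ fixed to $+$. By Theorem \ref{rsw},
\[
\av{\sigma_b\sigma_{b'}}_H\ge c,\qquad\av{\sigma_b\sigma_{b'}}_G\ls s^c .
\]
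Let $\eta_1\sim\mathrm P_H^{\{b,b'\}}$ and $\eta_2\sim\mathrm P_G^\emptyset$. By switching, $M$ connects $b$ to $b'$ with probability $\av{\sigma_b\sigma_{b'}}_G/\av{\sigma_b\sigma_{b'}}_H$. We fix $s$ so that this is at most $\frac12$.

Let $\gamma_0$ be the contour at distance $sL$ inside $\partial S$, and let $\gamma$ be a contour between $\gamma_0$ and $\partial S$. Insert $\h(\gamma_0)\h(\gamma)$ in the pair $(H,G)$, together with $\sigma_b\sigma_{b'}$ in $H$, the tails joining the two contours. The two extra sources of $\eta_2$ must lie in one cluster $\cK$ of $M$. By switching, the expectation equals
\[
\av{\sigma_b\sigma_{b'}}_H\ \mathbb E\sum_\cK\lambda_{\gamma_0}(\cK)\lambda_\gamma(\cK),
\]
where $\lambda_\gamma(\cK)$ is the sum of the $\lambda_e(C)$ over $e\subset\gamma$ and $C\subset\cK$. By Proposition \ref{cons}, whp the two factors agree for every cluster that meets both contours. If $b$ is not connected to $b'$, they are odd for the cluster of $b$. So the limit is at least $c$.

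Expand $\h(\gamma_0)$ into products of operators. Condition on $\sigma_b,\sigma_{b'}$ and on the spins around these operators, using \eqref{dom}. We obtain pure states $Y_i$ on $H$ and $X_i$ on $G$ such that
\begin{equation}\label{flux}
\sum_i\pm\,\h(\gamma;Y_i,X_i)\ge c,\qquad\sum_i\mu_B(Y_i)\,\mu_{B'}(X_i)\ls1,
\end{equation}
for squares or half-squares $B,B'$ whose doubles lie outside a small neighborhood of $\gamma_0$ and its interior. The constants depend neither on $L$ nor on the size of the box.

Let $\gamma$ run at distance $r$ from $\partial S$, with detours of size $\rho$ around the corners. By \eqref{gain}, the detours contribute $O((\rho/L)^c)$, which is small for a suitable fixed ratio $\rho/L$. By \eqref{gain} and \eqref{quasi}, the rest contributes $O((L/r)\,p(r,\rho)\,(r/L)^c)$. As $L$ is arbitrary,
\begin{equation}\label{plow}
p(r)/p(R)\gs(r/R)^{1-c}\qquad\text{for all }r<R .
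\end{equation}

\subsection{Factorization along a boundary}

Define $\delta(r,R)=(r/R)^{2-\ep}p(R)^2/p(r)^2$. For small $\ep$, \eqref{plow} gives
\begin{equation}\label{small}
\delta(r,R)\ls(r/R)^c,\qquad p(r)\,\delta(r,R)\ls p(R)\,(r/R)^{1+c}.
\end{equation}
Let $Y$ be a pure state on a domain lying above a horizontal $+$ boundary, standard at scale $R$ at the boundary point $v$. Let $Y_0$ be the reference state of Lemma \ref{rank} at scale one, centered at $v$. Apply that lemma to $O=\mu_{B_{r/2}}$ at dyadic scales. The errors are summable, so the limit
\[
\psi_v(Y)=\lim_{r\to0}\frac{\mu_{B_r(v)}(Y)}{\mu_{B_r(v)}(Y_0)}\ \asymp\ \frac{\mu_{B_R(v)}(Y)}{p(R)}
\]
exists. For two such states and any operator $O$ in $B_r(v)$, the same lemma gives
\begin{equation}\label{prop}
\left|\frac{O(Y)}{\psi_v(Y)}-\frac{O(Y')}{\psi_v(Y')}\right|\ls\|O\|\,p(r)\,\delta(r,R).
\end{equation}
If $|v-v'|\le r$, then $\psi_{v'}$ is a limit of operators of norm $O(1/p(r))$ in $B_{2r}(v)$. Choosing $Y'$ symmetric about the midpoint of $v$ and $v'$, we get
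\begin{equation}\label{holder}
\psi_{v'}(Y)=\psi_v(Y)\big(1+O(\delta(r,R))\big).
\end{equation}

For a boundary interval $I$ of length $r$, its \emph{arch} is the path that goes up by $r$, across, and down. Cut the legs into segments much shorter than their height. Let $X$ be regular in a neighborhood of $I$, on both sides of the line. By \eqref{gain}, the sum $\h(I;Y,X)$ along the arch converges. As a function of $Y$, it is given by an operator of norm $O(|X|_{\La_{Cr}(v)})$, for $v\in I$. By (C), it is additive in $I$.

Consider $\h(I;Y,X)/\psi_v(Y)$. By \eqref{prop} and \eqref{holder}, it is additive and independent of $Y$ and $v\in I$, up to errors $O(p(r)\delta(r,R))$. By \eqref{small}, these errors are $O(r^{1+c})$. As in Young's construction of the integral \cite{You}, the sums over finer and finer partitions therefore converge. The limit is an additive function $U^X$, linear in $X$ and independent of $Y$, with
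\begin{equation}\label{young}
\h(I;Y,X)=\int_I\psi_v(Y)\,dU^X(v),\qquad|U^X(I)|\ls p(r)\,|X|_{\La_{Cr}(v)} .
\end{equation}
Thus every state $X$ defines $U^X$ on all horizontal segments of its regular region, with tails leaving downward.

Let $u^X=\partial_xU^X$. It is smooth in $x$ if $X$ has been averaged over horizontal translations with a smooth weight. It is smooth in both variables if $X$ has been averaged in both directions. For general $X$, it is a distribution.

Let $\tilde u^X$ be the same field for domains lying below their boundary. It is obtained by rotating the construction by $\pi$ and turning the tail counterclockwise. Two such rotations turn the tail by $2\pi$, and a reflection reverses the sense of turning. The symmetries therefore act as follows:
\begin{equation}\label{sym}
\begin{aligned}
\text{rotation by }\pi:&\quad(u,\tilde u)\mapsto(\tilde u,-u),\\
\text{reflection in a vertical line}:&\quad(u,\tilde u)\mapsto\pm(u,-\tilde u),\\
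\text{reflection in a horizontal line}:&\quad(u,\tilde u)\mapsto\pm(\tilde u,u).
\end{aligned}
\end{equation}

\begin{lemma}\label{nonzero}
For every $L$ there is a state $X$, in an arbitrarily large box with $+$ boundary, with the following properties. It is regular outside a square, $|X|_B\ls1$ there, and $|U^X(I)|\gs p(L)$ for an interval $I$ of length $\asymp L$, at distance $\asymp L$ below that square.
\end{lemma}

\begin{proof}
In \eqref{flux}, let $\gamma$ consist of the four corner detours and of arches of size $r$. One arch contributes $\gs r/L$ in absolute value. After a rotation, it stands on an interval $I$ of the bottom side. Let $Y_*$ be the reference state at scale $cL$, and put
\[
X=\sum_i\pm\frac{\mu_{B_{Cr}}(Y_i)}{\mu_{B_{Cr}}(Y_*)}\,X_i .
\]
By \eqref{quasi}, $|X|_B\ls1$. By Lemma \ref{rank}, \eqref{small} and \eqref{young}, the contribution of the arch is $\psi_v(Y_*)U^X(I)+O((r/L)^{1+c})$. Take $r/L$ to be a small constant.
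\end{proof}

\subsection{Thin strips}

Let $Y_w$ live on a very long strip $\{-w\le y\le0\}$ with $+$ boundary. Its tail ends in a removed half-square of radius $\ell\ll w$ at the origin. Normalize it by inserting $\mu_{B_\ell}/p(\ell)$ in the Gibbs measure of the strip. Let $k_w(s)$ and $a_w(s)$ be the values of $\psi$ at $(s,-w)$ and at $(s,0)$. They are positive and even in $s$.

By \eqref{quasi}, applied at both ends of the tail, and by Theorem \ref{rsw},
\[
k_w(s)\asymp p(w)^{-2}\quad(|s|\le w),\qquad a_w(s)\asymp p(|s|)^{-2}\quad(4\ell\le|s|\le w),
\]
and both are $O(p(w)^{-2}e^{-c|s|/w})$ for $|s|\ge w$.

In particular, $\log a_1$ varies by at least $1$ over some fixed interval away from the origin. By \eqref{holder}, $1\ls\delta(r,1)/r$. Hence
\begin{equation}\label{pup}
p(r)\ls r^{1/2-\ep}\qquad(r\le1).
\end{equation}

For $|s|\ll w$, $a_w(s)$ is the expectation of a positive function of the spins within distance $2|s|$ of the origin. By Proposition \ref{two}, $|a_w(s)-a_{2w}(s)|\ls\delta(|s|,w)/p(w)^2$. So for all $|s|\ge4\ell$,
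\begin{equation}\label{adiff}
|a_w(s)-a_{2w}(s)|\ls p(w)^{-2}e^{-c|s|/w}.
\end{equation}

\begin{lemma}\label{strip}
There are numbers $\theta_w\asymp1$ and $\gamma_w=O(1)$ with the following property. Let $X$ be regular with $|X|\ls1$ on $\La_L(x,y)$, and averaged horizontally at a scale $\asymp L$. Then, for $w\ll L$,
\begin{equation}\label{diff}
u(x,y-w)=\theta_w\,u(x,y-2w)+w\gamma_w\,\partial_x\tilde u(x,y)+O\big(w^2p(L)/L^3\big).
\end{equation}
\end{lemma}

\begin{proof}
Take $(x,y)=0$. Apply (C) to the pair $(Y_w,X)$ and to the following closed contour: arches along both sides of the strip for $|s|\le\sqrt{wL}$, one of which passes around the removed half-square, and two vertical cross-sections. The cross-sections contribute $O(e^{-c\sqrt{L/w}}/p(w))$. Subtract the same identity for $2w$.

The arch around the origin, together with $\mu_{B_\ell}/p(\ell)$, is an operator without a tail, of norm $O(1/p(\ell))$. Its values in the two strips differ by $O(\Delta(C\ell,w)/p(\ell))$. By \eqref{plow}, this tends to zero with $\ell$. We take $\ell\to0$, along a subsequence for which the integrals of the kernels used below converge.

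On the bottom, the pattern of boundary signs is the same for all $s$. On the top, it is reversed at the origin, which changes the sign of odd operators. By \eqref{young}, up to an exponentially small error,
\[
\int k_w(s)u(s,-w)\,ds-\int k_{2w}(s)u(s,-2w)\,ds=\pm\int\operatorname{sgn}(s)\,(a_w-a_{2w})(s)\,\tilde u(s,0)\,ds ,
\]
with the integrals over $|s|\le\sqrt{wL}$. The kernels on the left are even, and the one on the right is odd. Also $|\partial_x^ju|+|\partial_x^j\tilde u|\ls p(L)/L^{j+1}$. Divide by $\int_{\mathbb R}k_w\asymp w/p(w)^2$ and expand in $s$, using \eqref{adiff}.
\end{proof}

\subsection{The Cauchy--Riemann equations}

\begin{proposition}\label{CR}
There are $\kappa>0$ and a choice of sign such that, for every state $X$, the function $F^X=u^X\pm i\tilde u^X$ is holomorphic in $\mathfrak z=x+i\kappa y$ on the regular region of $X$. It satisfies
\begin{equation}\label{Fbound}
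|F^X(z)|\ls\frac{p(r)}r\,|X|_{\La_r(z)} .
\end{equation}
It is not identically zero for the states of Lemma \ref{nonzero}.
\end{proposition}

\begin{proof}
Take a state from Lemma \ref{nonzero} and average it horizontally at a small fixed multiple of $L$. By \eqref{young}, $|u|\gs p(L)/L$ at some point. Since $\theta_w\asymp1$, \eqref{diff} shows that $u$ keeps its sign and order of magnitude on a vertical segment of length $cL$. So we may also average vertically. This gives a smooth $u$ with $|u|\gs p(L)/L$ at some point, while the first derivatives of $u$ and $\tilde u$ are $O(p(L)/L^2)$.

For this state, \eqref{diff} forces $1-\theta_w=O(w)$. Divide \eqref{diff} by $w$ and let $w\to0$ along a subsequence. We find constants $\alpha,\gamma$ such that, for all states,
\[
\partial_yu=\alpha u+\gamma\,\partial_x\tilde u .
\]
The state above shows that $|\alpha|\ls1/L$ for every $L$. So $\alpha=0$.

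If $\gamma$ were zero, $u$ would be constant on vertical lines. But by \eqref{gain}, the $u$ of that state is small far below $I$ when the box is large. So $\gamma\ne0$.

Rotating by $\pi$ and using \eqref{sym} gives $\partial_y\tilde u=-\gamma\,\partial_xu$. These are the Cauchy--Riemann equations with $\kappa=|\gamma|$. The bound \eqref{Fbound} follows from \eqref{young} and the mean value property.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:main}

\subsection{Polygons}

Let $\Omega$ be a polygon with sides parallel to the axes. Assume that the four \emph{marked points}, the ends of $I_1$ and $I_2$, are not corners. Let $t$ be the limit of $Z_N^{+-}/Z_N^{++}$ along the ultrafilter. Theorem \ref{rsw}(a), applied to a ring that enters $\Omega$ through $I_1$ and leaves through $I_2$, gives $t<1$.

Let $X_j$ be the pure state with $+$ on both arcs, normalized by the corresponding partition function, whose tail ends on $\Gamma_j$. Put $F_j=F^{X_j}$.

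\medskip\noindent
\emph{Step 1: $F_1$ and $F_2$ are not identically zero.} Suppose that $F_j\equiv0$. Let $X$ be a state from Lemma \ref{nonzero}. Compare the pure components of $X$, near a side of their box, with a translate of $X_j$, near a side of $I_1$ facing the same way. By \eqref{prop}, \eqref{small} and \eqref{Fbound}, $|F^X|\ls p(r)r^c$ at distance $r$ from a boundary segment. So $F^X\equiv0$, a contradiction.

\medskip\noindent
\emph{Step 2: growth.} Let $r$ be the distance from $z$ to $\partial\Omega$, and $\rho$ its distance to the marked points. Then $|X_j|_{\La_{cr}(z)}\ls(r/\rho)^c$. Near a free arc, this holds because an odd operator needs an open path to $I_1\cup I_2$. Near a wired arc, it holds because a circuit around $z$, possibly completed through the wired boundary, crosses the tail an odd number of times. By \eqref{pup} and \eqref{Fbound},
\begin{equation}\label{growth}
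|F_j(z)|\ls r^{-1/2-\ep}(r/\rho)^c ,
\end{equation}
where $\ep$ can be taken much smaller than $c$.

\medskip\noindent
\emph{Step 3: boundary values.} Let $z$ approach the boundary away from the corners and the marked points. In both cases of Lemma \ref{rank}, $P(X_0)\gs r$. So there is $a(z)\in\mathbb C$ such that, for every standard state $X$,
\begin{equation}\label{line}
F^X(z)=a(z)P(X)+O(r^{1/2-2\ep}),\qquad P(X)\in\mathbb R .
\end{equation}
Let $X$ be a real combination of $X_1$ and $X_2$, and let $X'$ be its mirror image in the normal line through $z$. By \eqref{growth} and \eqref{line}, $\operatorname{Im}\big(F^X\overline{F^{X'}}\big)\to0$. By \eqref{sym}, this means that $\operatorname{Im}(F^X)^2\to0$ on horizontal sides and $\operatorname{Re}(F^X)^2\to0$ on vertical sides. By Schwarz reflection, $(F^X)^2d\mathfrak z$ extends analytically across the sides and is real along them.

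\medskip\noindent
\emph{Step 4: the ratio is a M\"obius map.} As in \cite{Smi,CS}, consider the primitive of $(F^X)^2d\mathfrak z$. By \eqref{growth}, it is bounded near the corners and is $O(\rho^{-2\ep})$ near the marked points. Map $\Omega$ onto the upper half-plane, conformally in $\mathfrak z$, so that the marked points go to finite points $w_1,\dots,w_4$. After reflection, the differential has removable singularities at the corners and at most simple poles at the $w_k$. By polarization,
\[
F_iF_j\,d\mathfrak z=\frac{q_{ij}(w)\,dw}{\prod_k(w-w_k)},
\]
with real polynomials $q_{ij}$ of degree at most two. Thus $f=F_2/F_1=q_{12}/q_{11}$ is a real rational function. Its square $q_{22}/q_{11}$ has degree at most two, so $f$ has degree at most one.

\medskip\noindent
\emph{Step 5: its boundary values.} We claim that
\begin{equation}\label{ineq}
|f|\le t\ \text{ on }\Gamma_1,\qquad t\le|f|\le1/t\ \text{ on }I_1\cup I_2,\qquad|f|\ge1/t\ \text{ on }\Gamma_2 .
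\end{equation}
By \eqref{line}, $|f|=\lim_{r\to0}|P(X_2)/P(X_1)|$ at all but finitely many boundary points.

Near $\Gamma_1$, the states $X_1$ and $X_2$ have boundary spins $(+,+)$ and $\pm(+,-)$. Wire $I_1$ and $I_2$ separately in the graph with the half-square removed. Put $a_j=\av{\sigma_v\sigma_{I_j}}$ and $b=\av{\sigma_{I_1}\sigma_{I_2}}$. Griffiths' inequality gives $a_1\ge ba_2$ and $a_2\ge ba_1$. Hence
\[
\left|\frac{P(X_2)}{P(X_1)}\right|=\frac{|a_1-a_2|}{a_1+a_2}\le\frac{1-b}{1+b},
\]
and the right side tends to $t$ by (M2). In particular $t>0$, by Step 1. The arc $\Gamma_2$ is treated in the same way.

Near $I_1\cup I_2$, $P(X_j)$ is proportional to the probability that no open cycle crosses the tail to $\Gamma_j$ an odd number of times. This event for one value of $j$, together with the absence of a crossing from $I_1$ to $I_2$, implies it for the other value. By FKG, $P(X_1)\ge tP(X_2)$ and $P(X_2)\ge tP(X_1)$. This proves \eqref{ineq}.

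\medskip
Since $t<1$, $f$ is not constant, so it is a M\"obius map. By continuity, it sends the ends of $\Gamma_1$ to $\pm t$ and those of $\Gamma_2$ to $\pm1/t$. Therefore $t=t(Q^\kappa)$, where $Q^\kappa$ is the quad stretched vertically by $\kappa$.

\subsection{General quads and the value of $\kappa$}

Write $\overline\Omega=h([0,1]^2)$, where $h$ is a homeomorphism of the plane taking the vertical sides to $I_1,I_2$. Approximate
\[
h([-\ep,1+\ep]\times[\ep,1-\ep])\qquad\text{and}\qquad h([\ep,1-\ep]\times[-\ep,1+\ep])
\]
by polygonal quads $Q^-$ and $Q^+$ of the kind just treated. For large $N$, one passes from $Q^-$ to $Q$, and from $Q$ to $Q^+$, by adding edges and wiring sites to the two arcs. These operations decrease $Z^{+-}/Z^{++}$. The modulus is continuous under uniform convergence of the boundary curves. So the limit along the ultrafilter is $t(Q^\kappa)$ for every quad.

A square with its vertical sides wired and a square with its horizontal sides wired have the same limit, by the symmetry of $J$. This forces $\kappa=1$. The limit is thus $t(Q)$ for every ultrafilter, which proves the theorem.\qed

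\section{Crossing estimates: proof of Theorem \ref{rsw}}\label{s:rsw}

This section uses only Section \ref{s:ht} and the Appendix. Lengths are in lattice units.

\subsection{The two-point function in a box}

Let $B\subset D$, $\eta_1\sim\mathrm P_D^{\{b,y\}}$ and $\eta_2\sim\mathrm P_B^{\{x,x'\}}$. Switching gives
\begin{equation}\label{move}
G_D(b,y)\,G_B(x,x')\,\mathbb P[y\leftrightarrow x\text{ in }M]\le G_D(b,x)\,G_B(y,x').
\end{equation}
Put $g(n)=n^{-2}\sum_xG_{\La_n}(0,x)$.

\begin{lemma}\label{upper}
If $D$ has diameter at most $2n$, then $G_D(x,y)\ls g(7n)\,n/(1+|x-y|)$.
\end{lemma}

\begin{proof}
We use a geometric fact. Let two curves $\gamma,\gamma'$ have end-to-end vectors $a,a'$. Then the set of $u$ for which $\gamma'+u$ meets $\gamma$ has area at least $|a\wedge a'|$. Indeed, $(s,s')\mapsto\gamma(s)-\gamma'(s')$ has degree $\pm1$ as a map from the torus to $\mathbb R^2/(\Z a+\Z a')$.

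It suffices to bound $G_{\La_{4n}}(0,v)$ for $0<|v|\le2n$. Write $G=G_{\Z^2}$, and let $b$ be far away. Use \eqref{move} with $D\uparrow\Z^2$, $y=0$, $B=\La_{4n}(u)$, $x=u$, and $x'=u+v$ or $u+v^\perp$. Follow the path of $\eta_1$ from $0$ up to distance $n$, and that of $\eta_2$ from $u$ up to distance $|v|/2$. For one of the two orientations, they come within bounded distance for $\gs n|v|$ values of $u\in\La_{3n}$. Summing over $u$,
\[
n|v|\,G_{\La_{4n}}(0,v)\,G(0,b)\ls n^2g(7n)\max_{u\in\La_{3n}}G(u,b).
\]
If the lemma failed, iterating this inequality would make $G$ decay exponentially.
\end{proof}

\begin{lemma}\label{lower}
We have $g(2n)\asymp g(n)\asymp m(n)^2$, and \eqref{pair} holds. If $A,B$ are squares in the interior of a rectangle $D$, then
\begin{equation}\label{corr}
\sum_{x\in NA,\ y\in NB}G_{ND}(x,y)\gs N^4g(N).
\end{equation}
\end{lemma}

\begin{proof}
Call $N$ a \emph{record} if $g(n)/n\ge g(N)/N$ for all $n\le N$. Fix a record $N$ and write $g=g(N)$. Let $n=\ep N$, with $\ep$ small and fixed. By Lemma \ref{upper}, a positive proportion of the sites $u\in\La_n$ satisfy $|u|\gs n$ and $G_{\La_n}(0,u)\gs g$.

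\emph{Moving a source.} Take such a $u$, and let $v$ be $\pm u/2$ or $\pm u^\perp/2$. Use \eqref{move} with $B=\La_{2n}(y)\subset D\setminus\{b\}$, $x=y+v$ and $x'=y-v$. A path from $x$ to $x'$, together with its image under the rotation by $\pi$ about $y$, surrounds $y$ or passes through it. So by symmetry, the path of $\eta_2$ comes close to that of $\eta_1$, stopped when it leaves $B$, with probability at least $\frac12$. Also $G_B(x,x')\gs g\gs G_B(y,x')$. Hence
\[
G_D(b,y+v)\gs G_D(b,y).
\]
Start at any $x\in NA$ and make a first step $u$, for which there are $\gs N^2$ choices. Then reach $NB$ in boundedly many moves at a much smaller scale, avoiding $x$. This proves \eqref{corr} at records.

\emph{Comparison with the $+$ boundary.} Let $n=N/20$. Let $H$ be $\La_n$ with every site joined to the ghost by an edge of weight $x_0=c/(N^2\sqrt g)$. By Lemma \ref{upper} and the bound by pairings, $Z_H\ls Z_{\La_n}$. By \eqref{corr}, with probability at least $c$, $\eta_2\sim\mathrm P_H^\emptyset$ uses exactly two ghost edges, one near each of $(\pm n/2,0)$. The eight symmetric images of the path between them surround the origin. So this path comes close to any given path from $0$ to $\partial\La_n$ with probability at least $c/8$.

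Let $\eta_1$ have a source at $0$, on the graph $H$ with $+$ boundary added. Then $M$ joins $0$ to the ghost inside $H$ with probability at least $c$. Switching and concavity give
\[
m(n)\ls\av{\sigma_0}_H\ls x_0\sum_xG_{\La_n}(0,x)\ls\sqrt g .
\]

\emph{All scales.} It follows that $G(0,x)\ls g$ for $|x|\ge N$. With Lemma \ref{upper}, this gives $g(N')\le Cg+C(N/N')\,g(7N')$ for $N'\ge N$. Since $g(\cdot)$ is bounded, iteration yields $g(N')\ls g$ for $N'\ge CN$. The same bound then holds for all $N'\ge N$, because $n^2g(n)$ increases.

Now let $n$ be arbitrary, and let $N$ be the last record up to $n$. Then $g(n)\ge(n/N)g(N)$, so $n\ls N$ and $g(2n)\ls g(n)$. Thus $g(\ep n)\gs g(n)$ at every scale, and the preceding arguments apply at every scale. Finally, $g(n)\ls G_{\La_n}(0,u)\le m(cn)^2$.
\end{proof}

\subsection{Open circuits}

We prove (a). It suffices to treat free boundary conditions. Choose a cyclic chain of rectangles $D_1,\dots,D_k\subset NA$ going once around the hole, in which consecutive rectangles cross and the others are disjoint. Let $X_i$ count the pairs of sites, in two squares near the ends of $D_i$, that are connected in $D_i$. Put $X=\prod_iX_i$.

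By \eqref{corr} and FKG, $\mathbb EX\gs(N^4g(N))^k$. By Lemma \ref{upper} and the bound by pairings, $\mathbb EX^2\ls(N^4g(N))^{2k}$. By Lemma \ref{glue}, $\mathbb E[X;\text{ there is a circuit}]\gs\mathbb EX$. The Cauchy--Schwarz inequality gives (a).

\subsection{Connecting many paths at once}

\begin{lemma}\label{connect}
Fix at most $CN$ paths, called \emph{arms}, joining the two boundaries of $NA$. With probability at least $c$, they all become connected when $\eta\sim\mathrm P^\emptyset_{NA}$ and $\xi$ are added to them.
\end{lemma}

\begin{proof}
We start with two estimates for a sourceless $\eta$ on any subgraph $F$ of $NA$.

\emph{There are few large components.} A connected even graph $C$ is a component of $\eta$ with probability $\prod_{e\in C}x_e\cdot Z_{F\setminus C}/Z_F$. This increases when $F$ is intersected with a square containing $C$. In a square of side $10s$, explore the components one at a time. What remains is sourceless. By Lemma \ref{fsc}, with probability at least $c$ it has no component of diameter $s$ or more. So the expected number of components with diameter in $[s,2s)$ is $O((N/s)^2)$.

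\emph{Each arm meets a large component.} Let an arm pass through $z$, with $\La_{400s}(z)\subset F$. Condition on $\eta$ outside this square. By (a) and FKG, with probability at least $c$, $\omega$ has a circuit $\Gamma$ between the radii $100s$ and $200s$. Then $\eta$ and $\eta+\Gamma$ are equally likely. They cross the piece of the arm from $z$ to distance $300s$ with different parities. If all components meeting this piece have diameter less than $2s$, the parity is determined near its two ends, where $\eta$ and $\eta+\Gamma$ agree. So with probability at least $c$, the arm is attached to a component of diameter at least $2s$. Using disjoint squares along the arm, this fails with probability at most $e^{-cN/s}$.

\emph{Conclusion.} By Lemma \ref{fsc}, with probability at least $c$ the FK clusters meeting the middle curve of the ring are all small. Given these clusters, the configurations on the two sides are independent and sourceless, and each side contains a thinner ring. By (a), on the inner side $\eta$ contains a circuit $\Gamma$ with probability at least $c$.

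On the outer side, with high probability every arm is attached to some component. Let $C$ be a component with diameter in $[s,2s)$, where $s\le\rho N$. Condition on $C$ and on $\xi$ near $C$. The first arm attached to $C$, if there is one, is also attached to a component of diameter at least $2s$, except with probability $e^{-cN/s}$. The expected number of exceptions is at most $\sum_sC(N/s)^2e^{-cN/s}$, summed over dyadic $s\le\rho N$. This is small for small $\rho$.

So with probability at least $\frac12$, every arm is connected to one of $O(\rho^{-2})$ components. Choose one arm in each group. With probability at least $c$, $\xi$ attaches all the chosen arms to $\Gamma$.
\end{proof}

To prove (d), take $\eta_1\sim\mathrm P_{NA}^{S+S'}$ and $\eta_2\sim\mathrm P_{NA}^\emptyset$. Decompose $\eta_1$ into cycles and paths. The paths from $S$ to $S'$ are even in number, and there are $O(N)$ of them. If they are all connected in $M$, then $S$ can be paired in $M$. By switching, the latter event has probability $\av{\sigma_S}\av{\sigma_{S'}}/\av{\sigma_S\sigma_{S'}}$. So Lemma \ref{connect} gives (d), and hence (M1).

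For (b), split the ring into three. By (M1), wiring the two boundaries separately changes the law of $\eta$, and so of $\omega$, in the middle ring by a bounded factor. Wiring them together costs a further factor of at most two. So (b) follows from Lemma \ref{fsc}.

For (c), by (a) and (b), with probability at least $c$ some FK cluster stays inside the ring and contains a circuit. Its uniform even subgraph has odd winding with probability $\frac12$. Together with Lemma \ref{lower}, this completes the proof of Theorem \ref{rsw}.\qed

\section{Discussion}

In the planar case, crossing formulas and crossing estimates lead to the convergence of interfaces. Here an open path does not shield one side from the other exactly, so that argument does not apply as it stands.

\begin{question}
Show that the FK clusters converge to those of $\mathrm{CLE}_{16/3}$, and that the bulk two-point function decays with exponent $1/4$.
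\end{question}

We used the symmetries of the square in Section \ref{s:rsw}, in \eqref{sym}, and to find $\kappa$.

\begin{question}
Without these symmetries, does Theorem \ref{main} hold after a linear change of coordinates?
\end{question}

\appendix
\section{Gluing lemmas}

We use local surgery as in \cite{DST,NTW} and \cite[Appendix B]{ADTW}. Suppose that each configuration of an event has $K$ images, obtained by changing boundedly many edges, and that each image has boundedly many preimages. By finite energy, the event has at most $C/K$ times the probability of the set of images. Open paths and circuits are always chosen to be the first in a fixed order.

To \emph{glue} chosen curves at some of their crossing points, first close all the other edges near these points. Then go through the edges of short paths joining the curves, and open each edge unless its endpoints are already connected. Every opened edge is a bridge. It creates no cycle, and no new self-avoiding path between connected sets that are already joined. So the chosen curves remain the chosen ones.

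\begin{lemma}\label{glue}
Let $D_1,\dots,D_k$ be a chain of rectangles as in the proof of (a), and let $x_i,y_i$ lie at the two ends of $D_i$. Given that $x_i$ is connected to $y_i$ in $D_i$ for every $i$, there is a circuit with probability at least $c$.
\end{lemma}

\begin{proof}
Glue the chosen paths at their first crossing in each $D_i\cap D_{i+1}$, skipping an edge if its endpoints are connected in $D_i$ or in $D_{i+1}$. Since rectangles are simply connected, the result contains a closed walk going once around the hole. The chosen paths, and hence the places of the surgery, can be read off from the image.
\end{proof}

The next lemma uses Theorem \ref{rsw}(a), but none of its other parts.

\begin{lemma}\label{fsc}
For every $\ep>0$ there is $c>0$ such that, for all $N$, with probability at least $c$ the free FK configuration on $\La_N$ has no cluster of diameter more than $\ep N$.
\end{lemma}

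\begin{proof}
Suppose not, and fix $\delta>0$. By FKG, for suitable large $N$, two given squares of radius $\delta N$ are connected with probability as close to one as we like. Their centers differ by a vector $v$ with $|v|\ge\ep N/2$. By symmetry and monotonicity, the same holds for every edge $\{z,z'\}$ of the grid $\Z v+\Z v^\perp$, inside a window of size $O(N)$, under any boundary conditions.

Around each grid point place $K$ small separated rings, and outside them $K'$ large ones, all with radii between $\delta N$ and $\ep N/10$. Take $K'\gg K^4\gg1$, which is possible if $\delta$ is small. By (a), except with probability $O(e^{-cK})$, a positive fraction of the rings of each family contain a circuit.

\emph{Small circuits are joined.} Let $S$ be the square at $z'$, or one of the chosen circuits there. Suppose that its cluster crosses all the small rings at $z$ but meets none of their chosen circuits. Attach it to two of them by short paths, closing the other edges at the inner sites of these paths. There are $\gs K^2$ choices. In the image, the two attachment sites are the only sites at which a path from $S$ can first meet the chosen circuits. So the event has probability $O(K^{-2})$.

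Apply this to the square at $z'$. Then apply it in the opposite direction to each of the $K$ small circuits at $z$. With probability $1-O(1/K)$, some small circuit at $z$ is joined to some small circuit at $z'$. Choose a path in the window for every pair of circuits so joined.

\emph{The chosen paths at $z$ are joined.} Let $P,P'$ be two of them, and suppose that they are not connected in the union of the windows at $z$. Glue both to one of the large circuits. There are $\gs K'$ choices. In the image, some opened edge is pivotal for the connection between $P$ and $P'$ and touches one of them. At most two edges have this property, so the circuit can be recovered. The event therefore has probability $O(1/K')$, and there are $O(K^4)$ pairs $P,P'$.

Call $z$ \emph{good} if each of its four edges has a chosen path and all these paths are connected. We have shown that $z$ is good with probability arbitrarily close to one, whatever happens at distance more than $CN$. By continuity, this remains true at some $\beta<\beta_c$. A Peierls argument then gives an infinite FK cluster at that $\beta$, a contradiction.
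\end{proof}

\end{document}
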